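\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\dout}{\mathrm{out}}
\newcommand{\din}{\mathrm{in}}

\title{Approximate Distance Oracles for Directed Planar Graphs\\ with Many Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study distance queries in directed planar graphs whose vertices and arcs
may fail. Let $G$ have $n$ vertices and arc lengths in $[1,N]$. For any
$f\ge1$ and $0<\eps\le 1/2$ we construct an oracle of size
$\Ot((f+\eps^{-1})\,n\lg(nN))$. Given vertices $u,v$ and a set $F$ of at most
$f$ failed vertices and arcs, it returns a $(1+\eps)$-approximation of the
$u$-to-$v$ distance in $G-F$, in time $(f\eps^{-1}\lg n)^{O(1)}\lg(nN)$. The
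target may also be a vertex label, in which case the oracle approximates the
distance to the nearest surviving vertex with that label. Near-linear size
together with polylogarithmic query time was previously known for a single
failure. For two failures, distance oracles of near-linear size took about
$\sqrt n$ time per query.
\end{abstract}

\section{Introduction}

An ambulance has to reach a hospital, and a storm has just closed a dozen
streets. The dispatcher had plenty of time to study the map before the storm,
but did not know which streets would close. There is no time to study it
again. This is the \emph{failure-tolerant distance query problem}: preprocess
a network so that, given a source, a target and a short list of failures, the
remaining distance can be reported quickly.

We model the network as a directed planar graph, since some streets are
one-way, and we allow the answer to exceed the true distance by a factor of
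$1+\eps$. Without failures, Thorup~\cite{Thorup} achieved near-linear space
and nearly constant query time. Two decades later, Boneh, Chechik, Golan,
Mozes and Weimann~\cite{BCGMW} achieved near-linear space and polylogarithmic
query time for one failure. Whether this is possible for two or more failures
remained open.

\paragraph{Our results and approach}
We show that it is possible. For $f$ failures our oracle has stretch $1+\eps$,
size $\Ot((f+\eps^{-1})\,n\lg(nN))$ and query time
$(f\eps^{-1}\lg n)^{O(1)}\lg(nN)$; see Theorem~\ref{thm:main}. Here $N$ bounds
the ratio between arc lengths, and $\Ot$ hides powers of $\lg n$. The
dependence on $f$ is polynomial, so the oracle keeps near-linear size and
polylogarithmic query time for polylogarithmically many failures. The
construction is randomized and takes polynomial time. With high probability
the resulting oracle is correct on all queries.

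Thorup's decomposition splits the graph into a few directed paths and a few
pieces that contain no failure. A shortest surviving path alternates between
the two. Whenever it moves \emph{forward} along a separator path, we can
follow the separator instead. The difficulty is that it may work its way
\emph{backward} along a separator in $\Omega(n)$ small detours, through pieces
that depend on different failures. We can neither simulate these detours one
by one nor precompute their total length.

A stretch of backward detours, together with the part of the separator that
it passes, forms a short closed walk. We prove a dichotomy for such walks.
Each of them lies in a precomputed subgraph without failures, where a static
oracle applies, or it meets one of a few \emph{hubs}. A hub is a set of
vertices that stay close to each other, in both directions, after the
failures. A path needs to use each hub only once, so a crude bound on the
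diameter of a hub is enough.

A hub may be large and scattered over the plane, and merging it into one
vertex would destroy planarity. Here we use the idea of Mozes and
Skop~\cite{MS}. They showed that an artificial vertex representing a set can
be attached \emph{after} the graph has been separated, which makes the
distance to a set as easy to approximate as the distance to a vertex. We
prepare polylogarithmically many overlapping labels per vertex, so that every
hub and every subpath of a separator is a union of a few labels, whatever the
failures are. A query then reduces to a small number of vertex-label queries
in graphs without failures.

\section{Related Work}

For undirected planar graphs, Abraham, Chechik and Gavoille~\cite{ACG} gave
$(1+\eps)$-approximate distance labels of polylogarithmic size that tolerate
many failures. Their method moves along separator paths in both directions,
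which is not possible in a directed graph.

For directed planar graphs and one failure, Baswana, Lath and
Mehta~\cite{BLM} gave a near-linear exact oracle for a fixed source. Italiano,
Karczmarz and Parotsidis~\cite{IKP} gave a near-linear reachability oracle for
all pairs. The result closest to ours is that of Boneh et al.~\cite{BCGMW},
who obtained $(1+\eps)$-approximate distances under one failure. Theirs is a
labeling scheme, which is stronger than an oracle.

For several failures, the best distance oracles we know of are the exact ones
of Charalampopoulos, Mozes and Tebeka~\cite{CMT}. For constant $f$ they give
size $\Ot(n)$ with query time $\Ot(\sqrt n)$, and size $n^{f+1+o(1)}/q^{2f}$
with query time $\Ot(q)$. Polylogarithmic query time thus took space
$n^{f+1+o(1)}$. We are not aware of better bounds for stretch $1+\eps$. For
recent work on the related problem of dynamic planar reachability,
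see~\cite{KW}.

Section~\ref{sec:hubs} adapts techniques developed for undirected graphs.
Hierarchies of terminal sets, with trees that failures break into a few
intervals, come from the connectivity oracle of Duan and Pettie~\cite{DP}.
Versions that respect lengths, built from length-constrained expanders and
landmarks, underlie the constant-stretch structures
of~\cite{HLS,HLRS,Long}. We do not need expanders. We combine the greedy
spanner~\cite{ADDJS} with the exponential weights of online
routing~\cite{AAFPW}, and work in the roundtrip metric (see~\cite{RTZ}).

\section{Preliminaries}

The input $G$ is a directed planar graph with $n$ vertices, without loops or
parallel arcs, and with arc lengths in $[1,N]$. A length occupies $O(1)$
machine words. We write $|P|$ for the length of a walk $P$, and $\delta_H$ for
distance in a graph $H$. For a planar graph $H$, the size $|H|$ is its number
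of vertices.

A \emph{label} is a name for a set of vertices, and $\delta_H(u,\lambda)$ is
the distance from $u$ to the nearest vertex of $H$ with label $\lambda$. Each
vertex of $G$ may carry one input label. We also regard its own name as a
label, so vertex-to-vertex queries are a special case. A \emph{query} is a
triple $(u,\lambda,F)$ with $|F|\le f$ and $u\notin F$, and it asks for
$\delta_{G-F}(u,\lambda)$.

By subdividing every arc and rescaling, we may assume that only vertices
fail. We assume that $f\le n$. We also assume that $\eps\ge1/n$, since
otherwise Dijkstra's algorithm is within the claimed query time.

A \emph{dyadic interval of level $j$} in a sequence consists of the positions
in $[a2^j,(a+1)2^j)$, for an integer $a$. In a sequence of length $O(n)$,
every position lies in $O(\lg n)$ dyadic intervals, and every interval is a
disjoint union of $O(\lg n)$ of them. We use two standard facts.

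\begin{proposition}[\cite{AP}]\label{prop:cover}
For a metric on at most $n$ points and $r>0$, one can compute in polynomial
time a family of sets of diameter $O(r\lg n)$ such that every ball of radius
$r$ is contained in one of the sets, and every point lies in $O(\lg n)$ sets.
\end{proposition}

Infinite distances are allowed, by treating each class of points at finite
distance separately.

\begin{proposition}[see \cite{ADDJS}]\label{prop:girth}
An undirected graph with $a$ vertices and no cycle of at most $2k$ edges has
at most $a^{1+1/k}+a$ edges.
\end{proposition}

\section{The Oracles of Thorup and of Mozes and Skop}\label{sec:old}

This section collects the known results on which we build.

\subsection{The recursive decomposition}

\begin{definition}
A \emph{separator tree} of a graph $H$ is a binary tree of depth $O(\lg n)$.
Each node $t$ has a set $V_t\subseteq V(H)$ and at most nine vertex-disjoint
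directed paths in $H[V_t]$, called its \emph{spines}. The set of the root is
$V(H)$. The sets of the children of $t$ partition the vertices of $V_t$ that
are not on spines of $t$, and no arc joins the sets of the two children. At a
leaf $t$, the spines cover $V_t$.
\end{definition}

Every vertex of $H$ therefore lies on exactly one spine.

\begin{lemma}[\cite{Thorup}]\label{lem:thorup}
Let $G$ be a directed planar graph whose arcs have positive lengths, all at
most $\alpha$. In polynomial time one can compute a family of induced
subgraphs of $G$, each with a separator tree, such that:
\begin{enumerate}
\item every vertex lies in at most three of the subgraphs;
\item every path of length at most $\alpha$ lies in one of them;
\item every spine is a shortest path in $G$, of length at most $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We recall the construction, since we rely on the spines being shortest in all
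of $G$. Treat each weakly connected component separately, and let $L_0$
consist of one vertex. For odd $i$, let $L_i$ consist of the new vertices
within distance $\alpha$ \emph{from} the earlier layers. For even $i>0$, use
distance \emph{to} the earlier layers. The subgraphs are those induced by
three consecutive layers. If $L_i$ is the first layer met by a path of length
at most $\alpha$, then the path lies in $L_i\cup L_{i+1}\cup L_{i+2}$.

Attach each layer to the earlier ones by a shortest path forest. The result,
with directions ignored, is a spanning tree. Each of its root paths meets each
layer in a directed shortest path of $G$ of length at most $\alpha$.

To process a node $t$ of the separator tree of $G[L_i\cup L_{i+1}\cup
L_{i+2}]$, contract the layers before $L_i$ and the spines of the proper
ancestors of $t$ into a root. (For $i=0$, first attach a dummy root to $L_0$.)
The contracted set is connected, so the graph on $V_t$ and the root is planar,
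and it inherits a spanning tree. In a planar graph with a rooted spanning
tree, one can find three root paths whose removal leaves components of at most
half the total vertex weight~\cite{Thorup}. Apply this with unit weights on
$V_t$. Without the root, the three paths split into at most nine disjoint
spines. Distribute the remaining components between two children so that each
receives at most $2|V_t|/3$ vertices.
\end{proof}

\subsection{Vertex-label oracles}

The following is the main theorem of~\cite{MS}, combined with the remark on
multiple labels in the last section of that paper.

\begin{theorem}[Mozes and Skop]\label{thm:ms}
Consider a directed planar graph with $m\le n^{O(1)}$ vertices, whose positive
arc lengths have ratio $n^{O(1)}$, and in which each vertex has at most
$b\le n^{O(1)}$ labels. In polynomial time one can build an oracle of size
$O(b\,\eps^{-1}m\lg^2 n)$ that, given a vertex $x$ and a label $\lambda$,
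returns in $\Ot(\eps^{-1})$ time a value between $\delta(x,\lambda)$ and
$(1+\eps)\delta(x,\lambda)$.
\end{theorem}

The label classes are arbitrary sets, and need not respect the embedding.

\section{Short Closed Walks under Failures}\label{sec:hubs}

We now prove the dichotomy described in the introduction. Planarity is not
used in this section.

\begin{lemma}\label{lem:hubs}
Let $H$ be a directed graph with at most $n$ vertices and positive arc
lengths. Let $\rho>0$ and $1\le s\le n^{O(1)}$. In expected polynomial time
one can construct
\begin{itemize}
\item vertex sets called \emph{clusters}, with each vertex in $O(\lg^2 n)$ of
them;
\item \emph{auxiliary labels}, $O(\lg^3 n)$ per vertex;
\item a data structure of size $O(s\,|V(H)|\lg^3 n)$.
\end{itemize}
Given a set $F$ of at most $f$ vertices, the data structure lists, in time
$(fs\lg n)^{O(1)}$, at most $Z=O(f^2s\lg^4 n)$ subsets of $V(H)\setminus F$,
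called the \emph{hubs} of $F$. Each hub is given as a union of auxiliary
labels. Moreover:
\begin{enumerate}
\item[(a)] If $x,y$ lie in the same hub, then
$\delta_{H-F}(x,y)\le\Delta=O(\rho\lg^2 n)$.
\item[(b)] Fix a closed walk $W$ of length at most $2\rho$ that visits no
vertex more than twice. With probability $1-O(e^{-s}\lg n)$ the following
holds for every $F$ disjoint from $W$: either $W$ lies in a cluster disjoint
from $F$, or $W$ meets a hub of $F$.
\end{enumerate}
The bounds $Z$ and $\Delta/\rho$ do not depend on $\rho$.
\end{lemma}

\begin{proof}
Let $k=\lceil\lg n\rceil$. Let $D=O(\lg n)$ be the diameter bound of
Proposition~\ref{prop:cover} for $r=4$, and let $\kappa=4s(3D+1)$. We build
sets of \emph{terminals} $A_0=V(H),A_1,A_2,\dots$ with
$|A_{i+1}|\le|A_i|/2$, stopping at the first empty set. There are at most
$k+1$ levels. We describe level $i$, and write $A=A_i$.

\emph{Weights.} Each vertex has a weight $w(v)$, initially $|A|/(\kappa n)$.
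The \emph{price} of an arc $xy$ is its length divided by $\rho$, plus $w(y)$.
The \emph{roundtrip price} of two vertices is the least price of a closed walk
through both. For fixed weights this is a metric.

Start with an undirected graph $\Gamma$ on $A$ without edges. While there are
terminals $a,b$ whose roundtrip price is at most $D$ and whose distance in
$\Gamma$ exceeds $2k$, do the following. Add the edge $ab$ to $\Gamma$, record
a closed walk $C_{ab}$ through $a$ and $b$ of price at most $D$, and multiply
the weight of each vertex of $C_{ab}$ by $1+1/\kappa$.

The graph $\Gamma$ has no cycle of at most $2k$ edges. By
Proposition~\ref{prop:girth} there are at most $3|A|$ iterations. Each adds at
most $D/\kappa$ to the total weight, so the final weights satisfy
\begin{equation}\label{eq:weight}
\sum_v w(v)\le\frac{(1+3D)|A|}{\kappa}=\frac{|A|}{4s}.
\end{equation}
A weight starts at $1/(\kappa n)$ or more, and is at most $D$ just before each
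multiplication. Hence each vertex lies on $O(\kappa\lg n)=O(s\lg^2 n)$
recorded walks. We store with each vertex the list of the corresponding edges
of $\Gamma$. Every recorded walk has length at most $D\rho$.

\emph{The next level.} Put each vertex $v$ of $H$ into $A_{i+1}$ independently
with probability $\min\{1,s\,w(v)\}$. Repeat the experiment until
$|A_{i+1}|\le|A|/2$. By~\eqref{eq:weight} and Markov's inequality, each trial
succeeds with probability at least $1/2$. So a fixed vertex set of weight more
than $1$ is disjoint from $A_{i+1}$ with probability at most $2e^{-s}$.

\emph{Clusters and labels.} The clusters of level $i$ are given by
Proposition~\ref{prop:cover}, applied with $r=4$ to the final roundtrip
prices. Let $K$ be one that meets $A$. Any two terminals in $K$ have roundtrip
price at most $D$. Since the loop has stopped, they are within distance $2k$
in $\Gamma$. Run a breadth-first search in $\Gamma$ from one of them, and let
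$T_K$ be the union of the tree paths to the others. This is a tree of depth at
most $2k$ with $O(k|K|)$ nodes. Store it, with its nodes numbered in preorder.
For each dyadic interval of the numbering, create an auxiliary label for the
vertices of $K\cap A$ in that interval. Summing over the levels gives the
stated bounds on clusters, labels and space.

\emph{Hubs.} Given $F$, consider every level and every cluster $K$ of that
level that meets both $F$ and the terminals. There are $O(f\lg^2 n)$ such
clusters. Delete from $T_K$ all edges whose recorded walks meet $F$. There are
$O(fs\lg^2 n)$ of them, and they are found from the stored lists. For each
resulting subtree, its vertices in $K\cap A$ form a hub, unless the subtree is
a single failed vertex.

A subtree with at least one edge has no failed vertex, because $C_{ab}$
contains $a$ and $b$. So hubs are disjoint from $F$, and they cover
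$(K\cap A)\setminus F$. Deleting $d$ edges cuts the preorder into at most
$2d+1$ intervals, each inside one subtree. This gives the description by
labels, and the bounds on the time and on $Z$.

Two vertices of a hub are joined by at most $4k$ surviving edges. Each of
these edges represents a closed walk in $H-F$ of length at most $D\rho$. This
proves (a) with $\Delta=4kD\rho$.

For (b), call a level $i$ \emph{bad} if the vertex set of $W$ has final weight
more than $1$ at that level and is disjoint from $A_{i+1}$. The probability
that some level is bad is at most $2(k+1)e^{-s}$. Suppose that none is, and
let $i$ be the last level such that $W$ meets $A_i$. Then $W$ misses
$A_{i+1}$, so its vertex set has weight at most $1$ at level $i$. The price of
$W$ is therefore at most $2+2=4$, and $W$ lies in a cluster $K$ of level $i$.
If $K$ meets $F$, then any vertex of $W$ in $A_i$ belongs to
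$(K\cap A_i)\setminus F$, and hence to a hub.
\end{proof}

\section{Scale-$(\alpha,\eps)$ Failure-Tolerant Distance Oracle}\label{sec:scale}

Following Thorup, we first obtain a small additive error at one scale.
Fix $\alpha$, and suppose that all arc lengths lie in $[\alpha/n^2,\alpha]$.
Until Section~\ref{sec:final}, $H$ is one of the subgraphs of
Lemma~\ref{lem:thorup}, and failures outside $H$ are ignored.

We apply Lemma~\ref{lem:hubs} to $H$ with $s=cf\lg n$, for a sufficiently
large constant $c$. We choose $\rho$ so that
\begin{equation}\label{eq:rho}
Z(\Delta+2\rho)=\eps\alpha .
\end{equation}
Then $Z$ and $\alpha/\rho$ are both $(f\eps^{-1}\lg n)^{O(1)}$. From now on, a
label is an input label, a vertex name or an auxiliary label.

\subsection{The data structure}

For a node $t$ of the separator tree, let $E_t$ be the set of arcs with an
endpoint in $V_t$. We associate two \emph{pieces} with $t$. The \emph{full
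piece} has arc set $E_t$ and \emph{interior} $V_t$. The \emph{rim piece}
consists of the arcs of $E_t$ with no endpoint in the set of a child of $t$,
and its interior is empty. An endpoint of an arc of a piece is a
\emph{boundary vertex} if it is not in the interior. Each spine is contained
in the interior of a given piece or is disjoint from it. The total size of all
pieces is $O(|H|\lg n)$.

Let $R$ be a piece and let $I$ be a subpath of a spine outside its interior.
Let $Y$ be either another such subpath, or the set of interior vertices of $R$
with a given label. Define $\delta_R(I,Y)$ as the least length of a path from
$I$ to $Y$ that has at least one arc, uses only arcs of $R$, and has all its
internal vertices in the interior of $R$. Define $\delta_R(Y,I)$
symmetrically. Boundary vertices may not be used in the middle of such a path,
because some of them may have failed.

\begin{lemma}\label{lem:pieces}
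There is a data structure of size $O(\eps^{-1}|H|\lg^7 n)$ that, given $R$,
$I$ and $Y$, returns $(1+\eps)$-approximations $\tilde\delta_R(I,Y)$ and
$\tilde\delta_R(Y,I)$ of these quantities in $\Ot(\eps^{-1})$ time.
\end{lemma}

\begin{proof}
For each piece $R$ and each dyadic level $j$, build a graph $R^j$ from the
interior vertices and the arcs of $R$, as follows.
\begin{itemize}
\item If the head of an arc is a boundary vertex $y$, replace it by a new sink
that belongs to this arc alone. Label the sink with all dyadic intervals of
the spine of $y$ that contain $y$.
\item If the tail of an arc is a boundary vertex $x$, replace it by a source
that represents the level-$j$ dyadic interval of the spine of $x$ containing
$x$. Arcs with tails in the same interval share this source.
\item Interior vertices keep their labels, and arcs keep their lengths.
\end{itemize}

The graph $R^j$ is planar. To see this, draw each arc with a new sink next to
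the original arc, stopping just short of its head. Then contract the level-$j$
intervals of the spines outside the interior, which are disjoint paths of $H$,
and delete everything that is not needed.

We build the oracle of Theorem~\ref{thm:ms} for $R^j$. No arc enters a source
or leaves a sink. So when $I$ is a dyadic interval of level $j$, and $Y$ is a
dyadic interval or is given by a label, $\delta_R(I,Y)$ is a vertex-label
distance in $R^j$. (It is infinite if $I$ has no source.) A general query is a
minimum of $O(\lg^2 n)$ such queries. For $\delta_R(Y,I)$ we repeat the
construction with all arcs reversed.

The graphs $R^j$ have $O(|H|\lg^2 n)$ vertices in total, each with
$O(\lg^3 n)$ labels. The space bound follows from Theorem~\ref{thm:ms}.
\end{proof}

The oracle for $H$ stores:
\begin{enumerate}
\item the separator tree, with the position of each vertex on its spine and
its distance from the start of the spine;
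\item the clusters, labels and data structure of Lemma~\ref{lem:hubs};
\item the data structure of Lemma~\ref{lem:pieces};
\item for each cluster $K$, an oracle from Theorem~\ref{thm:ms} that gives
$(1+\eps)$-approximate distances $\tilde\delta_K(x,y)$ between vertices of
$H[K]$;
\item for each spine and each label occurring on it, the sorted list of its
occurrences.
\end{enumerate}
The total size is $O((\eps^{-1}\lg^7 n+f\lg^4 n)\,|H|)$.

\subsection{The query algorithm}

Consider a query $(u,\lambda,F)$ with $u\in V(H)$. A node $t$ is \emph{active}
if $V_t$ meets $F\cup\{u\}$. There are $O(f\lg n)$ active nodes. The
\emph{active pieces} are the rim pieces of active nodes and the full pieces of
their inactive children. The interior of an active piece contains no failure.
By the definition of a separator tree, a path whose internal vertices avoid
the spines of active nodes uses the arcs of a single active piece, and its
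internal vertices are interior to that piece.

Deleting $F$ from the spines of active nodes leaves $O(f\lg n)$ directed
paths, which we call \emph{tracks}. For vertices on the same track, $x\preceq
y$ means that $x$ equals or precedes $y$. Greedily partition the vertices of
each track into subpaths of length at most $\rho$, called \emph{segments}. A
track has at most $\alpha/\rho+1$ of them. Let $S=O(f\lg n\cdot\alpha/\rho)$
bound the total number of segments, and set
\[
h=2S\,(2Z+1+\lceil\alpha/\rho\rceil)+2Z+1,\qquad \eta=\eps\alpha/h .
\]
Segments are needed only in the analysis. The algorithm uses a second greedy
partition of the tracks, into subpaths of length at most $\eta$, called
\emph{cells}. The numbers of cells and of hubs, as well as $h$ and
$\alpha/\eta$, are $(f\eps^{-1}\lg n)^{O(1)}$. The cells are found by binary
search on the stored distances. For a vertex $x$ on a track, let $x^-$ be the
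part of its cell up to $x$, and let $x^+$ be the part from $x$ on. Both
include $x$.

\paragraph{Estimates}
Let $X$ be a hub or the label $\lambda$, and let $x$ be on a track. Define
$\dout(x,X)$ as the minimum of
\begin{itemize}
\item the distance along the track from $x$ to the first vertex of $X$ at or
after $x$, if there is one;
\item $\eta+\tilde\delta_R(x^+,X)$, over all active pieces $R$.
\end{itemize}
Here $\tilde\delta_R(x^+,X)$ is the minimum over the labels that make up $X$.
Define $\din(X,y)$ symmetrically, from the last vertex of $X$ at or before $y$
and from the values $\tilde\delta_R(X,y^-)+\eta$.

For $x,y$ on tracks, let $e(x,y)$ be the minimum of the following.
\begin{enumerate}
\item[(E1)] The distance from $x$ to $y$ along their track, if $x\preceq y$.
\item[(E2)] $2\eta+\tilde\delta_R(x^+,y^-)$, over all active pieces $R$.
\item[(E3)] $\tilde\delta_K(x,y)$, over all clusters $K$ that contain $x$ and
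$y$ and are disjoint from $F$.
\item[(E4)] $\dout(x,X)+\Delta+\din(X,y)$, over all hubs $X$.
\end{enumerate}
Every finite candidate is at least the length of a walk that avoids $F$. For
(E4) this uses Lemma~\ref{lem:hubs}(a). Hence
\begin{equation}\label{eq:sound}
e(x,y)\ge\delta_{H-F}(x,y),\qquad \dout(x,\lambda)\ge\delta_{H-F}(x,\lambda).
\end{equation}
Each estimate is computed in time $(f\eps^{-1}\lg n)^{O(1)}$.

\paragraph{The search}
We keep a table with an entry $M[C,i]$ for each cell $C$ and each integer
$0\le i\le 8\alpha/\eta$. An entry is empty or holds a vertex of $C$.
Initially $M[C,0]=u$ for the cell $C$ of $u$, and all other entries are empty.

We perform $h$ rounds. In a round, we go over all nonempty entries $x=M[C,i]$
and all table positions $(C',i')$ with $i'\ge i$. Say that a vertex $y\in C'$
\emph{passes} if $e(x,y)\le(i'-i)\eta$. If the last vertex of $C'$ passes, we
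use binary search to find a passing vertex $y$ that is first in $C'$ or whose
predecessor does not pass. We set $M[C',i']=y$ if that entry is empty or holds
a later vertex.

The test need not be monotone along $C'$. We only use the following property:
if $b\in C'$ and every vertex of $b^+$ passes, then the search returns some
$y\preceq b$.

The answer is the minimum of $i\eta+\dout(M[C,i],\lambda)$ over all nonempty
entries. The running time is $(f\eps^{-1}\lg n)^{O(1)}$. By~\eqref{eq:sound}
and induction, $\delta_{H-F}(u,M[C,i])\le i\eta$ for every nonempty entry. So
the answer is never less than $\delta_{H-F}(u,\lambda)$, regardless of the
random choices.

\subsection{The quality of the approximation}

Suppose that $\delta_{H-F}(u,\lambda)\le\alpha$. Fix a shortest
$u$-to-$\lambda$ path $P$ in $H-F$, chosen without reference to the random
choices. Let $p_0=u,p_1,\dots,p_m$ be the vertices of $P$ that lie on tracks,
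in order. Write $P[j,j']$ for the subpath from $p_j$ to $p_{j'}$, and call
$P[j-1,j]$ \emph{step $j$}. Each step uses a single active piece.

A pair $j<j'$ is a \emph{backward pair} if $p_j$ and $p_{j'}$ lie on the same
segment, $p_{j'}\prec p_j$, and $|P[j,j']|\le\rho$. Let $W(j,j')$ be the
closed walk formed by $P[j,j']$ and the part of the segment from $p_{j'}$ to
$p_j$. It avoids $F$, has length at most $2\rho$, and visits no vertex more
than twice. There are at most $n^2$ backward pairs. By Lemma~\ref{lem:hubs}(b)
and the choice of $s$, the following holds with probability at least
$1-n^{-2f-4}$:
\begin{quote}
$(\ast)$ For every backward pair, $W(j,j')$ lies in a cluster disjoint from
$F$ or meets a hub.
\end{quote}

An index $j$ \emph{enters} a hub $X$ if step $j+1$ has an internal vertex in
$X$, or the segment of $p_j$ has a vertex of $X$ at or after $p_j$. It
\emph{leaves} $X$ if step $j$ has an internal vertex in $X$, or the segment of
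$p_j$ has a vertex of $X$ at or before $p_j$.

\begin{definition}
A pair $j<j'$ is a \emph{hop with surcharge $\gamma$} if
\[
e(x,y)\le(1+\eps)\,|P[j,j']|+\gamma
\qquad\text{for all } x\in p_j^-,\ y\in p_{j'}^+ .
\]
\end{definition}

\begin{lemma}\label{lem:hop}
A pair $j<j'$ is a hop with surcharge $4\eta$ in each of the following cases:
\begin{enumerate}
\item[(i)] $j'=j+1$;
\item[(ii)] $p_j$ and $p_{j'}$ lie on the same track and $p_j\preceq p_{j'}$;
\item[(iii)] it is a backward pair, and $W(j,j')$ lies in a cluster $K$
disjoint from $F$.
\end{enumerate}
It is a hop with surcharge $4\eta+\Delta+2\rho$ if
\begin{enumerate}
\item[(iv)] $j$ enters some hub $X$ and $j'$ leaves $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in p_j^-$ and $y\in p_{j'}^+$. Then $p_j\in x^+$ and $p_{j'}\in y^-$.

In case (i), use (E2) with the piece that contains the step. In case (ii), the
track is a shortest path, so its part from $p_j$ to $p_{j'}$ has length at most
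$|P[j,j']|$. Hence (E1) gives $e(x,y)\le|P[j,j']|+2\eta$.

In case (iii), the cell of $y$ is not later than the cell of $x$. If
$x\preceq y$, they lie in the same cell and (E1) gives $e(x,y)\le\eta$.
Otherwise $p_{j'}\preceq y\prec x\preceq p_j$. The parts of the track from $x$
to $p_j$ and from $p_{j'}$ to $y$ then belong to $W(j,j')$. So $H[K]$ contains
an $x$-to-$y$ walk of length at most $|P[j,j']|+2\eta$, and (E3) applies.

In case (iv), $\dout(x,X)$ is at most $\eta+\rho$, or at most
$\eta+(1+\eps)\ell$, where $\ell$ is the length of step $j+1$ up to its first
internal vertex in $X$. Likewise, $\din(X,y)$ is at most $\eta+\rho$, or at
most $\eta+(1+\eps)\ell'$, where $\ell'$ is the length of step $j'$ from its
last internal vertex in $X$. These two portions of $P[j,j']$ share no arc,
even when $j'=j+1$. Now use (E4).
\end{proof}

The next lemma shows that $P$ can be covered by few hops, although $m$ may be
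as large as $\Omega(n)$.

\begin{lemma}\label{lem:chain}
If $(\ast)$ holds, there is a chain $0=j_0<j_1<\dots<j_r=m$ with $r\le h$ in
which every consecutive pair is of one of the types (i)--(iv), and type (iv)
is used at most $Z$ times.
\end{lemma}

\begin{proof}
Scan the indices, starting at $0$ and stopping at $m$. Suppose the scan is at
$j<m$. If some hub is entered by $j$ and left by a later index, choose such a
hub and \emph{jump} to the last index that leaves it. Otherwise \emph{advance}
to $j+1$. A jump is a pair of type (iv). No hub is used for two jumps, so
there are at most $Z$ jumps.

For a hub $X$, let $a_X$ be the first index that enters $X$ and from which the
scan advances, if there is such an index. No index after $a_X$ leaves $X$,
since otherwise the scan would have jumped from $a_X$. Call a visited index
\emph{special} if it is $m$, or is some $a_X$, or is the start of a jump.
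There are at most $2Z+1$ special indices. The other visited indices form at
most $2Z+1$ \emph{runs} of consecutive integers, each followed by a special
index.

We claim that if a backward pair $j<j'$ lies within a run, then $W(j,j')$
meets no hub. Suppose that it contains a vertex $z$ of a hub $X$. There are
three possibilities.
\begin{itemize}
\item If $z$ is internal to step $i$, where $j<i\le j'$, then $i-1$ enters $X$
and $i$ leaves $X$.
\item If $z=p_i$, where $j\le i\le j'$, then $i$ both enters and leaves $X$.
\item If $z$ lies on the segment between $p_{j'}$ and $p_j$, then $j'$ enters
$X$ and $j$ leaves $X$.
\end{itemize}
In each case some index in $[j,j']$ enters $X$. The scan advances from every
index of a run, so $a_X$ exists and $a_X\le j'$. In each case some index in
$[j,j']$ also leaves $X$, so $a_X\ge j$. Thus the run contains a special
index, a contradiction. By $(\ast)$, every backward pair within a run is of
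type (iii).

Cut the runs greedily into \emph{blocks} of consecutive indices, each spanning
a subpath of $P$ of length at most $\rho$. Each cut accounts for a separate
portion of $P$ of length more than $\rho$. So there are at most
$2Z+1+\alpha/\rho$ blocks.

We cross a block as follows. From the current index $j$, go to the last index
$j'$ of the block such that $p_{j'}$ is on the segment of $p_j$. If $j'\ne j$,
this pair is of type (ii) or (iii). Then go to $j'+1$, by a pair of type (i),
and repeat until the block has been left. Each segment is handled at most once
per block, so a block takes at most $2S$ pairs. Each special index other than
$m$ takes one more pair, which is the move made by the scan. The total is at
most $h$.
\end{proof}

\begin{lemma}\label{lem:scale}
If $\delta_{H-F}(u,\lambda)\le\alpha$, then with probability at least
$1-n^{-2f-4}$ the answer is at most $\delta_{H-F}(u,\lambda)+8\eps\alpha$.
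\end{lemma}

\begin{proof}
Assume $(\ast)$, and take the chain of Lemma~\ref{lem:chain}. Let $\gamma_q$
be the surcharge that Lemma~\ref{lem:hop} gives for its $q$-th pair. Set
$i_0=0$ and
\[
i_q=i_{q-1}+\Bigl\lceil\bigl((1+\eps)|P[j_{q-1},j_q]|+\gamma_q\bigr)/\eta\Bigr\rceil .
\]
By~\eqref{eq:rho} and the choice of $\eta$,
\[
i_r\eta\le(1+\eps)|P[0,m]|+5h\eta+Z(\Delta+2\rho)
=(1+\eps)|P[0,m]|+6\eps\alpha .
\]
In particular, all the $i_q$ are within the range of the table.

Let $C_q$ be the cell of $p_{j_q}$. We claim that, from the end of round $q$
on, $M[C_q,i_q]$ holds a vertex of $p_{j_q}^-$. This is true for $q=0$. In
round $q$ the algorithm examines $x=M[C_{q-1},i_{q-1}]\in p_{j_{q-1}}^-$
together with the position $(C_q,i_q)$. By the definition of a hop, every
vertex of $p_{j_q}^+$ passes. So the binary search returns a vertex of
$p_{j_q}^-$. Entries only move earlier, which proves the claim.

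At the end, $x=M[C_r,i_r]$ lies in $p_m^-$. Either $p_m$ has label $\lambda$,
or the rest of $P$ runs from $p_m$ through the interior of one active piece
and ends there. In both cases
$\dout(x,\lambda)\le\eta+(1+\eps)(|P|-|P[0,m]|)$. The answer is therefore at
most $(1+\eps)|P|+6\eps\alpha+\eta\le|P|+8\eps\alpha$.
\end{proof}

\subsection{Failure-tolerant distance oracle}\label{sec:final}

It remains to combine the scales. For each power of two $\alpha$ with
$2\le\alpha\le4nN$, form a graph $G_\alpha$ from $G$ by deleting the arcs
longer than $\alpha$ and raising all lengths below $\eps\alpha/n$ to that
value. Its arc lengths lie in $[\alpha/n^2,\alpha]$. Apply
Lemma~\ref{lem:thorup} to $G_\alpha$, and build the oracle above for each
resulting subgraph. These subgraphs have at most $3n$ vertices in total for
each $\alpha$.

To answer $(u,\lambda,F)$, return $0$ if $u$ has label $\lambda$. Otherwise,
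for every $\alpha$, query the at most three subgraphs containing $u$, and
return the smallest answer. Since lengths were only increased, no answer is
less than $d=\delta_{G-F}(u,\lambda)$.

Suppose that $d$ is finite and positive, and choose $\alpha$ with
$\alpha/4<d\le\alpha/2$. A shortest path has length at most
$d+\eps\alpha\le\alpha$ in $G_\alpha$, so it lies in one of the subgraphs. By
Lemma~\ref{lem:scale}, except with probability $n^{-2f-4}$, that subgraph
returns at most $d+9\eps\alpha\le(1+36\eps)d$. There are at most
$n\cdot2n\cdot n^{2f}$ queries, and each relies on just one subgraph. So all
of them are answered within this bound with probability at least $1-1/n$.
Replacing $\eps$ by $\eps/36$, we obtain our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a vertex-labeled directed planar graph with $n$ vertices and arc
lengths in $[1,N]$. Let $f\ge1$ and $0<\eps\le1/2$. In expected polynomial
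time one can construct an oracle of size
\[
O\bigl((\eps^{-1}\lg^7 n+f\lg^4 n)\,n\lg(nN)\bigr)
\]
with the following properties. Given a vertex $u$, a vertex or label
$\lambda$, and a set $F$ of at most $f$ vertices and arcs, it returns in time
$(f\eps^{-1}\lg n)^{O(1)}\lg(nN)$ a value that is at least
$\delta_{G-F}(u,\lambda)$. With probability at least $1-1/n$ over the
construction, the value is at most $(1+\eps)\,\delta_{G-F}(u,\lambda)$ for all
queries simultaneously.
\end{theorem}

\section{Concluding Remarks}

Planarity was used for two purposes: to separate the graph by shortest paths,
and to answer vertex-label queries in graphs without failures. The closed
walks that make several failures difficult were handled by
Lemma~\ref{lem:hubs}, which holds in every directed graph.

\paragraph{Related problems}
A query may also insert up to $f$ new arcs with positive lengths, even arcs
that violate planarity. A shortest path then alternates between new arcs and
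paths of $G-F$. It suffices to make $O(f^2)$ queries among the source, the
target and the endpoints of the new arcs, and to run Dijkstra's algorithm on
the results. Changing the length of an arc is a failure followed by an
insertion.

The factor $f$ in the space bound comes only from the union bound over all
queries. If each fixed query merely has to succeed with high probability, we
can take $s=O(\lg n)$, and the size becomes $\Ot(\eps^{-1}n\lg(nN))$.

Several questions remain. The polynomial in the query time has high degree,
and we have not tried to reduce it. Our construction is neither deterministic
nor near-linear in time. Finally, the query algorithm probes its data
structures adaptively, so it does not yield a labeling scheme. We leave open
whether the approximate distance labels of~\cite{BCGMW} can be extended to
several failures.

\end{document}
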